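\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bM}{{\bf M}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bX}{{\bf X}}
\newcommand{\by}{{\bf y}}
\newcommand{\bsig}{{\boldsymbol\sigma}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{note}{Note}

\begin{document}

\title[Units in subspaces and norm form equations]{Units in linear subspaces and sharp bounds for the number of solutions of norm form equations}
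\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-degenerate norm form equation $F(\bX)=\pm1$ of degree $r$ in $n$
variables has at most $2(5r)^{n-1}$ solutions when $r$ is large in terms of $n$, and
that it can have $r^{n-1}/(n-1)!$ solutions. This extends the linear bound of Bombieri
and Schmidt for Thue equations to any number of variables. In the earlier bounds, the
exponent of $r$ was at least of order $n^{3}$.

The upper bound comes from a result on the $S$-units in a linear subspace, which also
applies to degenerate forms. With it, we answer two questions of Voutier. For
three-variable norm forms not arising from full modules, the largest number of families
of solutions has order $r^{2}$. In any number of variables, we characterise the spaces
for which the number of families is bounded independently of the module.
\end{abstract}

\maketitle

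\section{Introduction}

\subsection{Norm form equations}

Let $K$ be a number field of degree $r$ and let $\alpha_{1},\ldots,\alpha_{n}\in K$ be
linearly independent over $\bbQ$. Write
$\ell(\bX)=\alpha_{1}X_{1}+\cdots+\alpha_{n}X_{n}$, $\cM=\ell(\bbZ^{n})$ and
$V=\ell(\bbQ^{n})$. By a {\it norm form} with module $\cM$ we mean a polynomial
\[
F(\bX)=aN_{K/\bbQ}(\ell(\bX)),\qquad a\in\bbQ^{*},
\]
whose coefficients lie in $\bbZ$. We identify $\bx\in\bbZ^{n}$ with $\ell(\bx)\in\cM$.

\begin{definition}
For a subfield $E$ of $K$, put $V^{E}=\{y\in V: yE\subseteq V\}$. The form $F$ is
{\it non-degenerate} if $V^{E}=0$ whenever $E$ has infinitely many units, that is,
whenever $E$ is neither $\bbQ$ nor imaginary quadratic.
\end{definition}

Schmidt \cite{Schm1} proved that if $F$ is non-degenerate, then
\begin{equation}
\label{eq:nf}
|F(\bx)|=1,\qquad \bx\in\bbZ^{n},
\end{equation}
has finitely many solutions. For $n=2$, Bombieri and Schmidt \cite{BS} showed that
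there are $O(r)$ solutions, and this order is attained.

For $n\geq3$, the first bound depending only on $n$ and $r$ is due to Schmidt
\cite{Schm2}. Evertse reduced it to $(2^{33}r^{2})^{n^{3}}$ in \cite{E1}, and the main
result of \cite{E2} gives $(16r)^{n^{3}/3+O(n^{2})}$. We know of no general bound with a
smaller exponent of $r$.

We show here that the correct exponent is $n-1$. Throughout, we put
\[
B(n,r,s)=\max\left\{5sr,\ (2n)^{cns}\right\},
\]
where $c$ is a sufficiently large, effectively computable, absolute constant.

\begin{theorem}
\label{thm:main}
Let $n\geq2$.

{\rm (a)} If $F$ is a non-degenerate norm form of degree $r$ in $n$ variables, then
\eqref{eq:nf} has at most $2B(n,r,1)^{n-1}$ solutions. In particular, there are at most
$2(5r)^{n-1}$ solutions when $r\geq(2n)^{cn}$.

{\rm (b)} For every $r\geq2n-1$, there is such a form for which $F(\bx)=1$ has at least
$\binom{r+n-2}{n-1}\geq r^{n-1}/(n-1)!$ solutions.
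\end{theorem}

\begin{note}
For all $r$, the bound in (a) is at most $(2n)^{O(n^{2})}r^{n-1}$. Since $r\geq n$, the
dependence on $n$ is improved too. We have not computed $c$, so the earlier bounds may
be numerically better when both $n$ and $r$ are small.
\end{note}

\subsection{Families of solutions}

A degenerate equation can have infinitely many solutions. Schmidt \cite{Schm1} showed
that they fall into finitely many families.

\begin{definition}
For a subfield $E$ with $V^{E}\neq0$, put $\cM^{E}=\cM\cap V^{E}$. Its {\it ring of
coefficients} is $\cO_{\cM}^{E}=\{b\in E: b\cM^{E}\subseteq\cM^{E}\}$. Let
$\cU_{\cM}^{E}$ be the group of $b\in\cO_{\cM}^{E}$ with $N_{E/\bbQ}(b)=1$. A
{\it family} of solutions of $F(\bx)=1$ is a set $\mu\,\cU_{\cM}^{E}$, where
$\mu\in\cM^{E}$ is a solution. The {\it number of families} is the least number of them
needed to cover all the solutions.
\end{definition}

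Voutier \cite{Vout} found that this number is unbounded as $\cM$ runs through the full
modules of any field of degree at least $3$. For three-variable forms not arising from
full modules, he bounded it by $10^{969}r^{10}$. He asked when the number of families is
independent of the module, and what the true order of growth is in the three-variable
case. The next two results answer these questions, the first being understood as a
question about boundedness.

\begin{theorem}
\label{thm:families}
Let $V$ be an $n$-dimensional $\bbQ$-subspace of $K$, and let $F$ run through the norm
forms whose module spans $V$.

{\rm (a)} If $\dim_{\bbQ}V^{E}\leq2$ for every subfield $E$ with infinitely many units,
then $F(\bx)=1$ has at most $2B(n,r,1)^{n-1}$ families of solutions.

{\rm (b)} Otherwise, the number of families is unbounded.
\end{theorem}

\begin{corollary}
\label{cor:ternary}
Let $n=3$ and $[\bbQ(\alpha_{2}/\alpha_{1},\alpha_{3}/\alpha_{1}):\bbQ]>3$. Then
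$F(\bx)=1$ has $O(r^{2})$ families of solutions, and at most $50r^{2}$ once $r$ exceeds
an absolute constant. For every $r\geq5$, there is such an equation with at least
$r(r+1)/2$ families.
\end{corollary}

\subsection{Units in a subspace}

Our upper bounds are deduced from one statement, in the setting introduced by Evertse
and Gy\H{o}ry \cite{EG} for general decomposable form equations.

Let $k$ be a number field and let $S$ be a set of $s$ places of $k$ that includes the
archimedean ones. Let $A$ be a product of finite extensions of $k$, with
$\dim_{k}A=r$. For a $k$-subalgebra $E$ of $A$ (always containing $1$), let $U_{E}$ be
the unit group of the integral closure in $E$ of the $S$-integers of $k$.

\begin{theorem}
\label{thm:units}
Let $V$ be a $k$-subspace of $A$ of dimension $n\geq1$ and let $B\geq B(n,r,s)$. There
are $u_{1},\ldots,u_{t}\in U_{A}$ and $k$-subalgebras $E_{1},\ldots,E_{t}$ of $A$, with
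$u_{i}E_{i}\subseteq V$, such that
\[
V\cap U_{A}=\bigcup_{i=1}^{t}u_{i}U_{E_{i}}
\qquad\text{and}\qquad
\sum_{i=1}^{t}B^{\dim_{k}E_{i}}\leq B^{n}.
\]
In particular, $t\leq B^{n-1}$.
\end{theorem}

The corresponding bound for $t$ in \cite[Theorem~1]{EG} is $(2^{33}r^{2})^{e(n)s}$,
with $e(n)=n(n+1)(2n+1)/3-2$. In Theorem~\ref{thm:units}, the exponent of $r$ is best
possible and does not depend on $s$. Here is one consequence.

\begin{corollary}
\label{cor:primes}
Let $F$ be a norm form with $V^{E}=0$ for all $E\neq\bbQ$, and let $p_{1},\ldots,p_{m}$
be primes. There are at most $2B(n,r,m+1)^{n-1}$ primitive $\bx\in\bbZ^{n}$ for which
$|F(\bx)|$ is a product of powers of $p_{1},\ldots,p_{m}$.
\end{corollary}

As in \cite{Schm2,E1,EG}, we cover the solutions by proper subspaces and use induction
on $n$. As there, a solution is shown to make some product of $n$ conjugate linear forms
small in comparison with their determinant. To reach $r^{n-1}$, however, we can afford
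only $O(r)$ hyperplanes at each step, far fewer than the number of such products. Two
observations make this possible.

First, a fixed set of at most $2n-1$ forms, averaged over the Galois group, controls the
height of every solution, with constants that do not involve $r$. Unless a solution is
extremely close to the zero set of one form, a random conjugate of this set detects it
with probability at least about $r^{-7/8}$. A sample of $o(r)$ conjugates therefore
detects all such solutions, and we apply the theorem of Evertse and Ferretti \cite{EF}
only to the sample.

Second, consider the solutions that are extremely close to the zero set of one form.
The Subspace Theorem alone would lose a factor of $\log r$ here. But solutions of
comparable height either lie in a subspace of codimension two, which costs little in the
induction, or span hyperplanes that are themselves very good approximations to the form.
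There are at most four such hyperplanes. This last step uses the Thue--Siegel principle
\cite{Bomb} together with a gap principle, as Bombieri and Schmidt did for $n=2$.

Two questions remain. For large $r$, the largest number of solutions of \eqref{eq:nf},
divided by $r^{n-1}$, lies between $1/(n-1)!$ and $2\cdot5^{n-1}$. Is it at most
$C^{n}/(n-1)!$ for an absolute constant $C$? Can the subspaces of codimension two be
dispensed with, so that $O_{n}(r)$ hyperplanes contain all the solutions?

\section{Preliminary Lemmas to the Proof of Theorem~\ref{thm:units}}
\label{sect:lemmas}

We call the elements of $\cX=V\cap U_{A}$ {\it solutions}. In this section, $n\geq2$ and
we assume that
\begin{itemize}
\item[(A1)] $\{b\in A: bV\subseteq V\}=k$;
\item[(A2)] $\cX$ is not contained in a union of $n$ proper subspaces of $V$.
\end{itemize}
We fix a real number $R\geq\max\{r,(2n)^{c_{1}ns}\}$, where $c_{1}$ is a large absolute
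constant. All implied constants are absolute and independent of $c_{1}$. So we may use
any finite number of inequalities of the shape
$(2n)^{O(ns)}(\log R)^{O(1)}\leq R^{\theta}$, with $\theta>0$ fixed. Note that
$[k:\bbQ]\leq2s$.

Let $\Omega$ be a finite Galois extension of $k$, with group $G$, such that there are $r$
homomorphisms of $k$-algebras $A\to\Omega$. We regard them as linear forms on $V$. They
have rank $n$, they are permuted by $G$, and their values at solutions are $S$-units.

If the place $v$ of $k$ lies over the place $p$ of $\bbQ$, normalise $|\cdot|_{v}$ to
equal $|\cdot|_{p}^{[k_{v}:\bbQ_{p}]/[k:\bbQ]}$ on $\bbQ$, and fix an extension of it to
$\Omega$. Put $\eps_{v}=[k_{v}:\mathbb{R}]/[k:\bbQ]$ for archimedean $v$ and
$\eps_{v}=0$ otherwise, so that $\sum_{v}\eps_{v}=1$. Let $\|\cdot\|_{v}$ be the maximum
norm. The absolute logarithmic height of a non-zero vector $\by$ over $\Omega$ is
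\[
h(\by)=\frac{1}{|G|}\sum_{\sigma\in G}\sum_{v}\log\|\sigma\by\|_{v}\geq0.
\]
For a number $y$, $h(y)$ means $h((1,y))$. The norm and height of a linear form or a
matrix are those of its vector of coefficients.

\subsection{A choice of coordinates}

Let $\cF$ be a set of our forms that has rank $n$. For a basis $I\subseteq\cF$ (a set of
$n$ independent forms, in a fixed order) and solutions $x,y$, put
\[
\delta_{I}(x)=\frac{\det I}{\prod_{L\in I}L(x)},\qquad
\Phi(x)=h\left((\delta_{I}(x))_{I}\right),\qquad
\rho(x,y)=h\left(\left(\frac{L(x)}{L(y)}\right)_{L\in\cF}\right).
\]
Determinants are taken with respect to a $k$-basis of $V$, and $\Phi$ does not depend on
its choice. Both $\Phi$ and $\rho$ are unchanged when $V$, $x$ and $y$ are divided by an
element of $U_{A}$.

\begin{lemma}
\label{lem:frame}
We can choose $\cF$ with $|\cF|\leq2n-1$ such that, for all $x,y\in\cX$,
\[
\rho(x,y)\leq2n\left(\Phi(x)+\Phi(y)\right).
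\]
\end{lemma}

\begin{proof}
Take a basis $I_{0}=\{L_{1},\ldots,L_{n}\}$ and write each other form as
$L=\sum_{j}c_{j}(L)L_{j}$. Define a graph on the forms by joining $L$ to $L_{j}$ when
$c_{j}(L)\neq0$. No form vanishes on $V$, so every component meets $I_{0}$.

Suppose that there is more than one component, and fix one of them. Define an
endomorphism $\pi$ of $V\otimes\Omega$ by $L_{j}\pi=L_{j}$ for $L_{j}$ in this component
and $L_{j}\pi=0$ otherwise. Then $L\pi=L$ for every $L$ in the component and $L\pi=0$ for
every other $L$. So $\pi$ is multiplication by an idempotent, other than $0$ and $1$, of
$A\otimes\Omega=\Omega^{r}$. But the condition $bV\subseteq V$ is linear in $b$, so by
(A1) only scalars preserve $V\otimes\Omega$. Hence the graph is connected.

Starting from $I_{0}$, repeatedly add a form that joins two components of the subgraph
chosen so far. After at most $n-1$ steps we reach a connected subgraph, which we take as
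$\cF$.

If $L\in\cF$ is joined to $L_{j}$, then replacing $L_{j}$ by $L$ in $I_{0}$ gives a basis
$I$ with $\delta_{I}(x)/\delta_{I_{0}}(x)=\pm c_{j}(L)L_{j}(x)/L(x)$. This number has
height at most $\Phi(x)$. Dividing it by the same number for $y$, and writing
$z_{L}=L(x)/L(y)$, we obtain $h(z_{L_{j}}/z_{L})\leq\Phi(x)+\Phi(y)$. Finally,
$h((z_{L})_{L\in\cF})$ is at most the sum of these heights over the edges of a spanning
tree of $\cF$.
\end{proof}

We fix such an $\cF$ and let $\cL=\{\sigma L:\sigma\in G,\ L\in\cF\}$. Thus
$|\cL|\leq R$. Once a basis of $V$ has been chosen, we identify $V$ with $k^{n}$ and put
\[
H=1+\log n+\max_{L\in\cL}h(L),\qquad T(x)=h(x)+H,\qquad \eta=\frac{1}{26n^{3}}.
\]
Let $\cX'$ be the set of solutions none of whose coordinates is zero.

\begin{lemma}
\label{lem:coords}
After dividing $V$ by a solution, we can choose a basis of $V$ such that

\noindent
{\rm (i)} every $L\in\cL$ has first coefficient $1$;

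\noindent
{\rm (ii)} for $v\notin S$, $\|L\|_{v}$ is the same for all $L\in\cL$;

\noindent
{\rm (iii)} $\Phi(x)+1\geq2\eta T(x)$ for all $x\in\cX'$.
\end{lemma}

\begin{proof}
Choose $x_{1}\in\cX$ with $\Phi(x_{1})\leq1+\inf\Phi$. Dividing by it, we may assume that
$x_{1}=1$. Writing $\rho(x)=\rho(x,1)$, Lemma~\ref{lem:frame} gives
\begin{equation}
\label{eq:rho}
\rho(x)\leq4n(\Phi(x)+1).
\end{equation}

By Northcott's theorem, $\rho$ attains a minimum on every non-empty subset of $\cX$. For
$j=2,\ldots,n$, let $x_{j}$ minimise $\rho$ among the solutions outside the span of
$x_{1},\ldots,x_{j-1}$. Let $x_{n+1}$ minimise $\rho$ among the solutions
$\sum_{j}t_{j}x_{j}$ with all $t_{j}\neq0$. These choices are possible by (A2). Write
$x_{n+1}=\sum_{j}t_{j}x_{j}$ and take the basis $e_{j}=(t_{j}/t_{1})x_{j}$. Then
$e_{1}=1$, which gives (i). For $v\notin S$, we have
$\|L\|_{v}=\max_{j}|t_{j}/t_{1}|_{v}$, which gives (ii).

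Let $x\in\cX'$. By construction, $\rho(x_{j})\leq\rho(x)$ for $1\leq j\leq n+1$. So each
vector $\by_{j}=(L(x_{j})/L_{1}(x_{j}))_{L\in\cF}$ has height at most $\rho(x)$, and it
has an entry equal to $1$. We have $\by_{n+1}=\sum_{j\leq n}u_{j}\by_{j}$ with
$u_{j}=t_{j}L_{1}(x_{j})/L_{1}(x_{n+1})$. Cramer's rule, applied to the rows in $I_{0}$,
gives $h(\bu)\leq(n+1)\rho(x)+\log n!$.

The matrix $Y=(L(e_{j}))_{L\in\cF,\,j\leq n}$ is proportional to the matrix with columns
$u_{j}\by_{j}$. Therefore $h(Y)\leq(2n+1)\rho(x)+\log n!$. Each $L\in\cL$ has
$h(L)\leq h(Y)$, and Cramer's rule again gives $h(x)\leq(n-1)h(Y)+\rho(x)+\log n!$. Hence
\[
T(x)\leq(2n^{2}+n+1)\rho(x)+(n+1)\log n!+\log n+1\leq3n^{2}\rho(x)+n^{3},
\]
and (iii) follows from \eqref{eq:rho}.
\end{proof}

We use this basis from now on. For a linear form $L$ with $L(x)\neq0$, put
\[
\lambda_{v}(L,x)=\log\frac{n^{\eps_{v}}\|L\|_{v}\|x\|_{v}}{|L(x)|_{v}}\geq0.
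\]
By the product formula, for $L\in\cL$ and $x\in\cX$,
\begin{equation}
\label{eq:mean}
\frac{1}{|G|}\sum_{\sigma\in G}\sum_{v}\lambda_{v}(\sigma L,x)=\log n+h(L)+h(x)\leq T(x).
\end{equation}

\begin{definition}
A solution $x\in\cX'$ is {\it exceptional} for the pair $(L,v)\in\cL\times S$ if
$\lambda_{v}(L,x)>R^{7/8}T(x)$. It is {\it ordinary} if it is exceptional for no pair.
\end{definition}

\subsection{The Subspace Theorem}

In the next lemma, $w$ runs through the places of $\Omega$, and $|\cdot|_{w}$ is
normalised relative to $\Omega$ in the same way as $|\cdot|_{v}$ was relative to $k$.

\begin{lemma}
\label{lem:EF}
For each $w$, let $L_{1w},\ldots,L_{nw}$ be independent linear forms in $n$ variables
over $\Omega$, at most $R_{0}$ different forms occurring in all. Let $c_{jw}$ be real
numbers, zero for all but finitely many $w$, with $\sum_{j}c_{jw}=0$ for each $w$ and
$\sum_{w}\max_{j}c_{jw}\leq1$. Put
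\[
\Delta=\prod_{w}|\det(L_{1w},\ldots,L_{nw})|_{w},\qquad
H_{Q}(x)=\prod_{w}\max_{j}|L_{jw}(x)|_{w}Q^{-c_{jw}},
\]
and $H_{0}=\prod_{w}\max_{J}|\det J|_{w}$, where $J$ runs through the $n$-tuples of forms
that occur. For $0<\delta\leq1$, consider the pairs $(x,Q)$ with $x\in\Omega^{n}$ and
\[
H_{Q}(x)\leq\Delta^{1/n}Q^{-\delta},\qquad Q\geq\max\{H_{0}^{1/R_{0}},n^{1/\delta}\}.
\]

{\rm (i)} The points $x$ lie in at most
$10^{6}4^{n}n^{10}\delta^{-3}\log(3R_{0}/\delta)\log(\delta^{-1}\log3R_{0})$ proper
subspaces.

{\rm (ii)} There is a proper subspace $W_{0}$ of $\overline{\bbQ}^{n}$, of non-negative
weight, such that the values $Q$ in the pairs with $x\notin W_{0}$ lie in at most
$10^{5}4^{n}n^{10}\delta^{-2}\log(3R_{0}/\delta)$ intervals $[Q_{i},Q_{i}^{\omega})$,
where $\omega=\delta^{-1}\log3R_{0}$.

Here the weight of $W$ is $\sum_{w}\min_{J}\sum_{j\in J}c_{jw}$, the minimum being over
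the index sets $J$ for which $(L_{jw})_{j\in J}$ restricts to a basis of the dual of $W$.
\end{lemma}

\begin{proof}
These are Theorems~2.1 and 2.3 of \cite{EF}. There, $W_{0}$ maximises the ratio of weight
to codimension among the proper subspaces. Comparison with the zero subspace shows that
its weight is non-negative.
\end{proof}

We now translate this into our notation. Let $\cL^{*}$ consist of the coordinate forms
and of the quotients of the forms in $\cL$ by their non-zero coefficients. This set is
$G$-stable, contains $\cL$ and has at most $R^{2}$ elements. Each element has a
coefficient $1$ and height at most $H$.

A {\it system} $\bM$ is a choice, for every place $v$ of $k$, of independent forms
$M_{1v},\ldots,M_{nv}\in\cL^{*}$. An {\it array} $\ba=(a_{jv})$ consists of non-negative
reals, with $a_{jv}=0$ for $v\notin S$. We put $|\ba|=\sum_{j,v}a_{jv}$ and, for non-zero
$x\in k^{n}$,
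\[
\psi_{\bM}(\ba,x)=|\ba|+\sum_{v}\Bigl(\log|\det(M_{1v},\ldots,M_{nv})|_{v}
-n\max_{j}\bigl(\log|M_{jv}(x)|_{v}+a_{jv}\bigr)\Bigr).
\]
Decreasing the entries of $\ba$ by a total of $\theta$ decreases $\psi_{\bM}$ by at most
$\theta$.

Let $\bb$ be an array with $|\bb|\leq2n^{2}$ and put $\bar b_{v}=\sum_{j}b_{jv}/n$. If
there are $g_{v}$ places $w$ over $v$, then for each of them there is $\tau_{w}\in G$
with $|y|_{w}=|\tau_{w}y|_{v}^{1/g_{v}}$ for $y\in\Omega$. Take
\begin{equation}
\label{eq:data}
L_{jw}=\tau_{w}^{-1}M_{jv},\qquad c_{jw}=\frac{\bar b_{v}-b_{jv}}{2ng_{v}},\qquad
R_{0}=R^{2}.
\end{equation}
These data satisfy the hypotheses of Lemma~\ref{lem:EF}. Since every form has a
coefficient $1$, we have $\log H_{0}\leq\log n!+R^{2}H\leq2R^{2}H$. So, for $T\geq H$,
$Q=e^{2nT}$ and $x\in k^{n}\setminus\{0\}$,
\begin{equation}
\label{eq:dict}
Q\geq H_{0}^{1/R_{0}}\qquad\text{and}\qquad
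H_{Q}(x)=\Delta^{1/n}\exp\bigl(-\psi_{\bM}(T\bb,x)/n\bigr).
\end{equation}

One kind of system will be used twice. Suppose that, for some of the places $v\in S$, we
are given $M_{v}\in\cL^{*}$ with $\|M_{v}\|_{v}=1$. Start with the coordinate forms at
all places and, at each given $v$, substitute $M_{v}$ for a coordinate whose coefficient
in $M_{v}$ is $1$. We call the resulting system {\it elementary}. All its determinants
are $\pm1$. Let $\ba$ have entries $a_{v}$ at the forms $M_{v}$ and zeros elsewhere. If
$a_{v}\leq\lambda_{v}(M_{v},x)$ for these $v$ and $|\ba|=2nT(x)$, then
\begin{equation}
\label{eq:elem}
\psi_{\bM}(\ba,x)\geq2nT(x)-n(h(x)+\log n)\geq nT(x).
\end{equation}

\begin{lemma}
\label{lem:box}
Fix a system $\bM$. The non-zero $x\in k^{n}$ for which there is an array $\ba$ with
\[
|\ba|\leq2n^{2}T(x)\qquad\text{and}\qquad\psi_{\bM}(\ba,x)\geq\eta T(x)-1
\]
lie in at most $(2n)^{O(ns)}(\log R)^{2}$ proper subspaces of $k^{n}$.
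\end{lemma}

\begin{proof}
We use the fact that at most $(e(C+1))^{m}$ vectors in $\bbZ_{\geq0}^{m}$ have sum at
most $Cm$. Write $T=T(x)$.

Suppose first that $T\geq4n^{2}/\eta$. Round each $a_{jv}/T$ down to a multiple $b_{jv}$
of $\eta/(2ns)$. There are $(2n)^{O(ns)}$ possible arrays $\bb$, each with
$|\bb|\leq2n^{2}$, and
\[
\psi_{\bM}(T\bb,x)\geq\eta T/2-1\geq\eta T/4.
\]
By \eqref{eq:dict}, the pair $(x,e^{2nT})$ satisfies the inequalities of
Lemma~\ref{lem:EF} with $\delta=\eta/(8n^{2})$. Part~(i) of that lemma, applied for each
$\bb$, gives the required bound.

Now suppose that $T<4n^{2}/\eta$. Here we use a pigeonhole argument from \cite{E3}. Round
each $a_{jv}$ down to a multiple of $1/(ns)$. This leaves $(2n)^{O(ns)}$ possible arrays
$\ba$, and now $\psi_{\bM}(\ba,x)\geq-2$. Fix $\ba$.

For each archimedean $v$, embed $\Omega$ in $\bbC$ so that
$|\cdot|_{v}=|\cdot|^{\eps_{v}}$, and scale the vector
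$(M_{jv}(x)e^{a_{jv}/\eps_{v}})_{j}$ to have maximum norm $1$. Divide the unit polydisc
into $(2n)^{O(n)}$ cells of diameter at most $1/(8n^{2})$ in this norm. Any $n$ vectors
in one cell have determinant at most $n!(8n^{2})^{1-n}\leq1/16$ in absolute value. So if
$x_{1},\ldots,x_{n}$ give the same cell at each archimedean place, then, for every $v$,
\[
\log\left|\det(M_{jv}(x_{l}))_{j,l}\right|_{v}+\sum_{j}a_{jv}
\leq\sum_{l}\max_{j}\bigl(\log|M_{jv}(x_{l})|_{v}+a_{jv}\bigr)-\eps_{v}\log16.
\]
At the finite places, this is the ultrametric inequality. If $x_{1},\ldots,x_{n}$ were
independent, then summing over $v$ and using the product formula would give
\[
0\leq-\frac{1}{n}\sum_{l}\psi_{\bM}(\ba,x_{l})-\log16\leq2-\log16<0.
\]
Thus each of the $(2n)^{O(ns)}$ choices of cells gives points in one proper subspace.
\end{proof}

\subsection{The ordinary solutions}

\begin{lemma}
\label{lem:ordinary}
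The ordinary solutions lie in at most $R/4$ proper subspaces of $V$.
\end{lemma}

\begin{proof}
For $v\notin S$, choose a basis $J_{v}\subseteq\cL$ with $|\det J_{v}|_{v}$ as large as
possible. For $\bsig=(\sigma_{v})\in G^{S}$ and $x\in\cX$, put
\[
Z(\bsig,x)=\sum_{v\notin S}\log|\det J_{v}|_{v}
+\sum_{v\in S}\max_{I}\log|\sigma_{v}\delta_{I}(x)|_{v},
\]
where $I$ runs through the bases in $\cF$. We say that $\bsig$ {\it detects} $x$ if
$Z(\bsig,x)\geq\eta T(x)-1$. Let $\bsig$ be chosen uniformly at random.

\smallskip
{\it Step 1. An ordinary solution $x$ is detected with probability at least
$p=\eta/(3nsR^{7/8})$.}

For $v\notin S$ and $\sigma\in G$, we have
$|\sigma\delta_{I}(x)|_{v}=|\det\sigma I|_{v}\leq|\det J_{v}|_{v}$. So the mean of
$Z(\bsig,x)$ is at least $\Phi(x)$. By Lemma~\ref{lem:coords}(iii), the mean of $Z+1$ is
at least $2\eta T(x)$.

For $v\in S$, expanding the determinant gives
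\[
\log|\sigma_{v}\delta_{I}(x)|_{v}\leq\sum_{L\in I}\lambda_{v}(\sigma_{v}L,x)-n\log\|x\|_{v}
\leq nR^{7/8}T(x)-n\log\|x\|_{v}.
\]
For $v\notin S$, Lemma~\ref{lem:coords}(ii) shows that $\lambda_{v}=\lambda_{v}(L,x)$ is
independent of $L\in\cL$ and that $\log|\det J_{v}|_{v}\leq n\lambda_{v}-n\log\|x\|_{v}$.
Moreover, $\sum_{v\notin S}\lambda_{v}\leq T(x)$ by \eqref{eq:mean}. As $h(x)\geq0$, we
conclude that $Z+1\leq3nsR^{7/8}T(x)$ for every $\bsig$. Comparing this with the mean
proves the claim.

\smallskip
{\it Step 2. The solutions detected by one $\bsig$ lie in a collection $\cW(\bsig)$ of at
most $(2n)^{O(ns)}(\log R)^{2}$ proper subspaces.}

There are at most $4^{ns}$ possibilities for the bases $I_{v}$ $(v\in S)$ at which the
maxima in $Z$ are attained, so we may fix them. Define a system $\bM$ as follows. For
$v\notin S$, take $J_{v}$. For $v\in S$, take the forms in $\sigma_{v}I_{v}$, each
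divided by a coefficient of largest $v$-adic absolute value.

Given a detected $x$, put $a_{jv}=\lambda_{v}(M_{jv},x)$ for $v\in S$. Then
$\log|M_{jv}(x)|_{v}+a_{jv}$ is independent of $j$, and it is zero for $v\notin S$. It
follows that $\psi_{\bM}(\ba,x)=Z(\bsig,x)$. So Lemma~\ref{lem:box} deals with the $x$
for which $|\ba|\leq2n^{2}T(x)$.

For any other $x$, we can choose indices $j_{v}$ with
$\sum_{v\in S}a_{j_{v}v}\geq2nT(x)$, and then $0\leq a_{v}\leq a_{j_{v}v}$ with sum
exactly $2nT(x)$. By \eqref{eq:elem}, Lemma~\ref{lem:box} applies to $x$ and the
elementary system built from the forms $M_{j_{v}v}$. There are at most $n^{s}$ such
systems, which proves the claim.

\smallskip
{\it Step 3. Sampling.}

We may take $\cW(\bsig)$ to depend only on the forms $\sigma_{v}L$ with $v\in S$ and
$L\in\cF$. There are at most $R^{2ns}$ possibilities for these, so the union $\cW$ of all
the collections $\cW(\bsig)$ has $\log|\cW|=O(ns\log R)$.

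For each ordinary $x$, the event that $x$ lies in a member of $\cW(\bsig)$ has
probability at least $p$. This event depends only on the intersection of all the members
of $\cW$ that contain $x$, and that is an intersection of at most $n$ members. Hence
there are at most $|\cW|^{n}$ different events.

Take $m=1+\lceil p^{-1}n\log|\cW|\rceil$ independent samples $\bsig$. Since
$|\cW|^{n}e^{-pm}<1$, there is an outcome in which each of these events occurs at least
once. The $m$ collections $\cW(\bsig)$ then cover all the ordinary solutions. Together
they have at most $(2n)^{O(ns)}R^{7/8}(\log R)^{3}\leq R/4$ members.
\end{proof}

\subsection{The exceptional solutions}

The next lemma is a form of the classical Thue--Siegel principle. We give a proof
because we need its dependence on the degree.

\begin{lemma}
\label{lem:TS}
There is an absolute constant $c_{2}$ with the following property. Let
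$\alpha_{1},\alpha_{2}\in\Omega$ satisfy $[\bbQ(\alpha_{1},\alpha_{2}):\bbQ]\leq D$,
$|\alpha_{i}|_{v}\leq1$ and $h(\alpha_{i})\leq H$. Then no $\gamma_{1},\gamma_{2}\in k$
satisfy
\[
h(\gamma_{1})\geq c_{2}DH,\quad h(\gamma_{2})\geq c_{2}Dh(\gamma_{1}),\quad
\log|\alpha_{i}-\gamma_{i}|_{v}\leq-c_{2}\sqrt{D}\,h(\gamma_{i})\quad(i=1,2).
\]
\end{lemma}

\begin{proof}
Suppose that they do, with $c_{2}\geq1000$. Put $t=D^{-1/2}$ and
$d_{i}=\lceil Y/h(\gamma_{i})\rceil$, where $Y$ is sufficiently large. We consider
polynomials $P$ of degree at most $d_{i}$ in $X_{i}$. The {\it index} of $P$ at a point
is the least value of $j_{1}/d_{1}+j_{2}/d_{2}$ for which the divided derivative
$\partial_{j_{1},j_{2}}P$ does not vanish there.

By Siegel's lemma \cite[Theorem~2.9.19]{BG}, a system of $m$ homogeneous linear equations
of height at most $h$, in $N>Dm$ unknowns and over a field of degree at most $D$, has a
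non-zero solution in $\bbZ^{N}$ whose entries have logarithmic size at most
$Dm(h+\log N)/(N-Dm)$. To have index at least $t$ at $(\alpha_{1},\alpha_{2})$, the
$N\sim d_{1}d_{2}$ coefficients of $P$ must satisfy $m\sim t^{2}d_{1}d_{2}/2$ equations
of height at most $(d_{1}+d_{2})(H+\log2)$. As $d_{2}\leq d_{1}$ and $H\geq1$, there is
such a non-zero $P\in\bbZ[X_{1},X_{2}]$ with coefficients at most $e^{4d_{1}H}$ in
absolute value.

Roth's lemma \cite[Lemma~6.3.7]{BG} says that if $0<\tau\leq1/2$, $d_{2}/d_{1}\leq\tau$
and $\min_{i}d_{i}h(\gamma_{i})\geq\tau^{-1}(h(P)+8d_{1})$, then $P$ has index at most
$4\sqrt{\tau}$ at $\gamma=(\gamma_{1},\gamma_{2})$. These conditions hold with
$\tau=1/(64D)$, since $768Dd_{1}H\leq Y$. Hence some divided derivative $P^{*}$ of $P$
has $P^{*}(\gamma)\neq0$ and index at least $t/2$ at $(\alpha_{1},\alpha_{2})$. Its
coefficients are integers of size at most $e^{O(d_{1}H)}=e^{O(Y)}$.

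Expand $P^{*}$ about $(\alpha_{1},\alpha_{2})$. Every term that occurs has
$j_{1}h(\gamma_{1})+j_{2}h(\gamma_{2})\geq tY/2$, and so
$\log|P^{*}(\gamma)|_{v}\leq O(Y)-c_{2}Y/2$. The trivial estimate at the other places of
$k$ contributes at most $O(Y)+d_{1}h(\gamma_{1})+d_{2}h(\gamma_{2})=O(Y)$. For $c_{2}$
large enough, this contradicts the product formula.
\end{proof}

Now fix $(L,v)\in\cL\times S$. Divide $L$ by a coefficient of largest $v$-adic absolute
value, and call the result $M$. Renumbering the coordinates, we may assume that its
coefficient vector is $\alpha=(\alpha_{1},\ldots,\alpha_{n-1},1)$. Then
$\|\alpha\|_{v}=1$, $h(\alpha)\leq H$ and $[\bbQ(\alpha):\bbQ]\leq2sR$.

\begin{lemma}
\label{lem:four}
At most four vectors $\beta\in k^{n-1}\times\{1\}$ satisfy
\begin{equation}
\label{eq:good}
\log\|\beta-\alpha\|_{v}\leq-R^{3/4}(h(\beta)+H).
\end{equation}
\end{lemma}

\begin{proof}
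Suppose that there are five, and let $\Theta_{1}\leq\cdots\leq\Theta_{5}$ be their values
of $h(\beta)+H$. Two consecutive vectors $\beta,\beta'$ differ in some coordinate $j$. By
Liouville's inequality and \eqref{eq:good},
\[
-h(\beta)-h(\beta')-\log2\leq\log|\beta_{j}-\beta_{j}'|_{v}\leq\log2-R^{3/4}(h(\beta)+H).
\]
So $\Theta_{l+1}\geq(R^{3/4}-1)\Theta_{l}\geq R^{2/3}\Theta_{l}$. In particular,
$\Theta_{3}\geq R^{4/3}H$ and $\Theta_{5}\geq R^{4/3}\Theta_{3}$.

Let $\gamma_{1}$ and $\gamma_{2}$ be coordinates of largest height in the third and fifth
vectors. Then $\Theta_{3}/(2n)\leq h(\gamma_{1})\leq\Theta_{3}$ and
$\Theta_{5}/(2n)\leq h(\gamma_{2})\leq\Theta_{5}$. With $D=2sR$, we have
$R^{4/3}/(2n)\geq c_{2}D$ and $R^{3/4}\geq c_{2}\sqrt{D}$. Thus $\gamma_{1}$,
$\gamma_{2}$ and the corresponding coordinates of $\alpha$ contradict Lemma~\ref{lem:TS}.
\end{proof}

\begin{lemma}
\label{lem:exceptional}
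The solutions that are exceptional for $(L,v)$ lie in the union of at most four
hyperplanes and at most $R^{1/4}$ subspaces of dimension at most $n-2$.
\end{lemma}

\begin{proof}
Take the elementary system built from $M$ at the single place $v$. Let $\bb$ have the
entry $2n$ at $M$ and zeros elsewhere. If $x$ is exceptional for $(L,v)$, then, by
\eqref{eq:dict} and \eqref{eq:elem}, the pair $(x,e^{2nT(x)})$ satisfies the inequalities
of Lemma~\ref{lem:EF} with $\delta=1/(2n)$.

We claim that $x\notin W_{0}$. For $w\mid v$, the number $c_{jw}$ in \eqref{eq:data} is
$(1-n)/(ng_{v})$ at the form $\tau_{w}^{-1}M$ and $1/(ng_{v})$ at the other forms. Since
$x\in k^{n}$ and $M(x)\neq0$, no $\tau_{w}^{-1}M$ vanishes at $x$. So a proper subspace
$W$ containing $x$ has weight $(\dim W-n)/n<0$, which proves the claim.

By Lemma~\ref{lem:EF}(ii), the values $T(x)$ therefore lie in at most $R^{1/4}$ intervals
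$[T_{0},\omega T_{0})$, where $\omega=2n\log(3R^{2})\leq R^{1/16}/n$. Consider the
exceptional solutions belonging to one interval. If their span has dimension at most
$n-2$, we take it as one of our subspaces. Otherwise, each of them is one of $n-1$
independent such solutions $x_{1},\ldots,x_{n-1}$. By Lemma~\ref{lem:four}, it suffices
to show that $x_{1},\ldots,x_{n-1}$ span a hyperplane $\beta\cdot x=0$ with $\beta$ as in
\eqref{eq:good}.

Let $\beta$ be the vector of signed maximal minors of the matrix with rows
$x_{1},\ldots,x_{n-1}$, and put $\Theta=n\omega T_{0}$. At every place $u$ of $k$, we
have $\|\beta\|_{u}\leq(n!)^{\eps_{u}}\prod_{l}\|x_{l}\|_{u}$. Hence
\[
h(\beta)+H\leq\log n!+\sum_{l}h(x_{l})+H\leq\sum_{l}T(x_{l})+H\leq\Theta.
\]
For $j<n$, the number $\beta_{j}-\alpha_{j}\beta_{n}$ is, up to sign, the determinant
obtained from our matrix by deleting column $j$ and replacing column $n$ by
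$(M(x_{l}))_{l}$. As the $x_{l}$ are exceptional,
\[
|\beta_{j}-\alpha_{j}\beta_{n}|_{v}\leq(n!)^{\eps_{v}}e^{-R^{7/8}T_{0}}\prod_{l}\|x_{l}\|_{v}.
\]
Since $h(\beta)\geq0$, we also have $\|\beta\|_{v}^{-1}\leq\prod_{u\neq v}\|\beta\|_{u}$.
Multiplying these estimates gives
\[
\frac{|\beta_{j}-\alpha_{j}\beta_{n}|_{v}}{\|\beta\|_{v}}
\leq\exp\bigl(\Theta-R^{7/8}T_{0}\bigr)
\leq\exp\bigl((1-R^{13/16})\Theta\bigr)\leq\tfrac{1}{2}\exp\bigl(-R^{3/4}\Theta\bigr).
\]
By the triangle inequality, $\|\beta\|_{v}\leq2|\beta_{n}|_{v}$. So $\beta_{n}\neq0$, and
$\beta/\beta_{n}$ satisfies \eqref{eq:good}.
\end{proof}

\section{Proof of Theorem~\ref{thm:units}}

We use induction on $n$, for all $k$, $S$ and $A$ at once, and we take $c=c_{1}+1$. We
may assume that $V$ contains some $u\in U_{A}$. If $n=1$, then $V\cap U_{A}=uU_{k}$ and
there is nothing more to prove. Let $n\geq2$ and put $E=\{b\in A: bV\subseteq V\}$. This
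is a subalgebra of $A$.

Suppose first that $E\neq k$. Write $E$ as a product of fields $k_{j}$, of degrees
$f_{j}$ over $k$. The idempotents of $E$ give decompositions $A=\prod A_{j}$,
$U_{A}=\prod U_{A_{j}}$ and $V=\prod V_{j}$, where $V_{j}$ is a non-zero $k_{j}$-subspace
of $A_{j}$. Let $n_{j}$ and $r_{j}$ be the dimensions of $V_{j}$ and $A_{j}$ over
$k_{j}$, and let $s_{j}\leq f_{j}s$ be the number of places of $k_{j}$ above $S$. Then
$\sum f_{j}n_{j}=n$ and $\sum f_{j}r_{j}=r$. It follows that $n_{j}<n$,
$n_{j}s_{j}\leq ns$ and $r_{j}s_{j}\leq rs$, so $B\geq B(n_{j},r_{j},s_{j})$.

By induction over the base field $k_{j}$, the set $V_{j}\cap U_{A_{j}}$ is a union of
cosets of the required kind, for $k_{j}$-subalgebras $E_{ji}$ that satisfy
\[
\sum_{i}B^{\dim_{k}E_{ji}}\leq\Bigl(\sum_{i}B^{\dim_{k_{j}}E_{ji}}\Bigr)^{f_{j}}\leq B^{f_{j}n_{j}}.
\]
Taking all products of these cosets proves the theorem for $V$.

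Now suppose that $E=k$, and put $R=B/(5s)$. As $(2n)^{ns}\geq5s$, we have
$R\geq\max\{r,(2n)^{c_{1}ns}\}$. We claim that $V\cap U_{A}$ lies in the union of at most
$\frac{9}{2}sR$ proper subspaces and at most $sR^{5/4}$ subspaces of dimension at most
$n-2$.

This is clear if (A2) fails. If (A2) holds, then Section~\ref{sect:lemmas} applies, and
the division in Lemma~\ref{lem:coords} does not affect the claim. The solutions outside
$\cX'$ lie in the $n$ coordinate hyperplanes. The ordinary ones are covered by
Lemma~\ref{lem:ordinary}, and the exceptional ones by Lemma~\ref{lem:exceptional},
applied to at most $sR$ pairs $(L,v)$. Since $n+R/4+4sR\leq\frac{9}{2}sR$, the claim
follows.

Finally, we apply the induction hypothesis, with the same $B$, to each of the non-zero
subspaces in the claim. The resulting cosets satisfy
\[
\sum_{i}B^{\dim_{k}E_{i}}\leq\tfrac{9}{2}sR\,B^{n-1}+sR^{5/4}B^{n-2}
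\leq\left(\tfrac{9}{10}+\tfrac{1}{25}\right)B^{n}<B^{n}.
\]
This completes the proof. \qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:primes}}
\label{sect:nf}

We return to the notation of the introduction, with $k=\bbQ$ and $A=K$. Suppose that
$F(\bx_{0})$ is an $S$-unit for some $\bx_{0}\in\bbZ^{n}$, and put
$\mu_{0}=\ell(\bx_{0})$. Then $F/F(\bx_{0})$ is the product of the conjugates of
$\ell/\mu_{0}$. At any place of the normal closure of $K$ not lying above $S$, each
conjugate has norm at least $1$, because it takes the value $1$ at $\bx_{0}$. By Gauss's
lemma, the product of these norms is at most $1$. So they all equal $1$, and
$\mu_{0}^{-1}\cM$ consists of $S$-integers. Consequently $\ell(\bx)/\mu_{0}\in U_{K}$
whenever $\bx\in\bbZ^{n}$ and $F(\bx)$ is an $S$-unit.

Apply Theorem~\ref{thm:units} to $\mu_{0}^{-1}V$, with $B=B(n,r,s)$. We find that all
such $\ell(\bx)$ lie in cosets $\mu_{i}U_{E_{i}}$, where
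\begin{equation}
\label{eq:cosets}
0\neq\mu_{i}\in V^{E_{i}}\qquad\text{and}\qquad\sum_{i}B^{[E_{i}:\bbQ]-1}\leq B^{n-1}.
\end{equation}

For Corollary~\ref{cor:primes}, take $S=\{\infty,p_{1},\ldots,p_{m}\}$. Every $E_{i}$ is
$\bbQ$, and each line $\mu_{i}\bbQ$ contains two primitive points.

For Theorem~\ref{thm:main}(a), take $S=\{\infty\}$. Each $E_{i}$ is $\bbQ$, with two
units, or is imaginary quadratic, with at most six. In both cases
$|U_{E_{i}}|\leq2B^{[E_{i}:\bbQ]-1}$, and the result follows from \eqref{eq:cosets}.

For Theorem~\ref{thm:main}(b), we adapt the usual example for Thue equations. The
polynomial $f(X)=(X-1)(X-2)\cdots(X-r)-1$ is irreducible, by a well-known argument of
Schur. Indeed, if $f=g_{1}g_{2}$ with $g_{1},g_{2}\in\bbZ[X]$ monic and non-constant, then
$g_{1}+g_{2}$ is non-zero, has degree less than $r$ and vanishes at $1,\ldots,r$, which is
impossible. Let $f(\xi)=0$, $K=\bbQ(\xi)$ and
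\[
F(\bX)=(-1)^{n-1}N_{K/\bbQ}\left(X_{1}+\xi X_{2}+\cdots+\xi^{n-1}X_{n}\right).
\]
We have $N_{K/\bbQ}(i-\xi)=-1$ for $1\leq i\leq r$. So the products
$(i_{1}-\xi)\cdots(i_{n-1}-\xi)$, with $1\leq i_{1}\leq\cdots\leq i_{n-1}\leq r$, give
$\binom{r+n-2}{n-1}$ distinct solutions of $F(\bx)=1$.

It remains to check that $F$ is non-degenerate. Let $0\neq y\in V^{E}$ and $\theta\in E$.
For $j\geq0$, write $y\theta^{j}=P_{j}(\xi)$, where $P_{j}\in\bbQ[X]$ has degree less than
$n$. The polynomial $P_{0}P_{j+1}-P_{1}P_{j}$ vanishes at $\xi$ and has degree at most
$2n-2<r$, so it is zero. Thus $P_{j}=P_{0}(P_{1}/P_{0})^{j}$ for all $j$. The powers of
$P_{1}/P_{0}$ therefore span a finite-dimensional space, which forces $P_{1}/P_{0}$ to be
constant. Hence $\theta\in\bbQ$, and $V^{E}=0$ for all $E\neq\bbQ$. \qed

\section{Proofs of Theorem~\ref{thm:families} and Corollary~\ref{cor:ternary}}

\begin{proof}[Proof of Theorem~\ref{thm:families}{\rm (a)}]
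We use \eqref{eq:cosets} with $S=\{\infty\}$. It suffices to cover the solutions in
$\mu_{i}U_{E_{i}}$ by $2B^{[E_{i}:\bbQ]-1}$ families. If $U_{E_{i}}$ is finite, the coset
has at most this many elements.

Otherwise, by hypothesis, $E=E_{i}$ is real quadratic and $V^{E}=\mu_{i}E$. Let
$\mu\in\cM^{E}$ be a solution. By the first paragraph of Section~\ref{sect:nf},
$\mu^{-1}\cM^{E}$ is a module of rank two that consists of integers of $E$. It contains
$1$, so it is an order of $E$ and equals $\cO_{\cM}^{E}$. Every solution in $\cM^{E}$ is
$\mu$ times a unit of this order, so two families suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}{\rm (b)}]
Let $E$ have infinitely many units and $\dim_{\bbQ}V^{E}\geq3$. If $E$ is a CM-field, we
replace it by its maximal real subfield, which has the same two properties. Every proper
subfield of $E$ now has smaller unit rank than $E$. After scaling $V$, we may assume that
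$E\subseteq V$.

Let $\cM_{0}$ be the module of algebraic integers in $V$, and let $\Gamma$ be the group of
units of $E$ of norm $1$. We shall take $\cM$ of finite index in $\cM_{0}$ and
$F=N_{K/\bbQ}(\ell)$, so that all the elements of $\Gamma\cap\cM$ are solutions.

A family $\mu\,\cU_{\cM}^{E'}$ that meets $\Gamma$ does so in a coset of
$\Gamma\cap\cU_{\cM}^{E'}$. If $E\not\subseteq E'$, this group has smaller rank than
$\Gamma$, and finitely many such families cannot cover a coset of a subgroup of finite
index in $\Gamma$. If $E\subseteq E'$, then $V^{E'}$ is an $E$-vector space meeting
$\Gamma$, so $E\subseteq V^{E'}$. Let $\mathcal{E}$ be the finite set of subfields $E'$
with $E\subseteq E'$ and $E\subseteq V^{E'}$.

It is therefore enough, given $N$, to find $\cM$ and a subgroup $\Gamma'$ of finite index
in $\Gamma$ such that $\cM$ contains $N$ cosets of $\Gamma'$ in $\Gamma$ and
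\begin{equation}
\label{eq:small}
\Gamma\cap\cO_{\cM}^{E'}\subseteq\Gamma'\qquad\text{for all }E'\in\mathcal{E}.
\end{equation}
For then each of these $N$ cosets needs its own family with $E'\in\mathcal{E}$.

Suppose that $[E:\bbQ]\geq3$. In proving Theorem~1 of \cite{Vout}, Voutier constructs a
full module $\cM_{N}$ of integers of $E$ that contains $N$ elements of $\Gamma$, distinct
modulo the group $\Gamma'$ of units of norm $1$ in its ring of coefficients. Choose $\cM$
with $\cM\cap E=\cM_{N}$. For $E'\in\mathcal{E}$, the group $\Gamma\cap\cO_{\cM}^{E'}$
preserves $\cM^{E'}\cap E=\cM_{N}$, so \eqref{eq:small} holds.

Now suppose that $E$ is real quadratic, with ring of integers $\bbZ[\theta]$. For each
$E'\in\mathcal{E}$, the space $V^{E'}$ is strictly larger than $E$. This is our
hypothesis if $E'=E$, and otherwise it holds because $E'\subseteq V^{E'}$. So there is a
linear map $\varphi:V\to\bbQ$, integral on $\cM_{0}$, that vanishes on $E$ but on none of
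these spaces.

Non-zero elements of $E$ act invertibly on $V^{E'}$. Hence the maps
$y\mapsto\varphi(y)$ and $y\mapsto\varphi(\theta y)$ are linearly independent on
$\cM_{0}^{E'}$, and they remain so modulo every large prime $q$. Put
\[
\cM=\{y\in\cM_{0}: q\mid\varphi(y)\},\qquad
\Gamma'=\Gamma\cap(\bbZ+q\theta\bbZ).
\]
For each $E'\in\mathcal{E}$, there is $y\in\cM^{E'}$ with $q\nmid\varphi(\theta y)$. If
$a,b\in\bbZ$ and $(a+b\theta)y\in\cM$, it follows that $q\mid b$. This gives
\eqref{eq:small}. Finally, $\cM$ contains $\Gamma$, and $[\Gamma:\Gamma']$ tends to
infinity with $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ternary}]
If $E\neq\bbQ$ and $\dim_{\bbQ}V^{E}=3$, then $E$ is cubic and $V=\alpha_{1}E$, contrary
to the hypothesis. So Theorem~\ref{thm:families}(a) gives at most $2B(3,r,1)^{2}$
families. In the example of Section~\ref{sect:nf} with $n=3$, we have $V^{E}=0$ for all
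$E\neq\bbQ$. Each family is then a single solution, and there are at least
$\binom{r+1}{2}$ of them.
\end{proof}

\end{document}
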